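\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[theorem]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\PFA}{\mathsf{PFA}}
\newcommand{\Mb}{\bar M}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\rest}{{\restriction}}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\trcl}{trcl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Col}{Col}
\setlist[enumerate]{label={\upshape(\arabic*)}}

\begin{document}

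\title{The consistency strength of large guessing models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Viale described the large cardinals above supercompactness by means of $\aleph_0$-guessing models. He proposed that $\aleph_1$-guessing models, which can exist at $\aleph_2$, should give these large cardinals back in inner models. The known results of this kind start from a given inner model of which the universe is a suitable extension. We show that a guessing model of large order type produces such a model by itself.

If there are $\aleph_1$-guessing models $M$ of arbitrarily large size with $\kappa_M=\aleph_2$, then $\aleph_2$ is supercompact in an inner model, and this hypothesis is equiconsistent with its counterpart for $\aleph_0$-guessing models. A single $\aleph_1$-guessing model with $\aleph_2<\kappa_M<|M|$ yields a model of $\ZFC$ with an almost huge cardinal. Finally, the hierarchy of $\aleph_1$-guessing models at $\aleph_2=2^{\aleph_0}$, graded by order type, interleaves in consistency strength with the $n$-huge cardinals. No fine structure or iterability hypothesis is used.
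\end{abstract}

\maketitle

\section{Introduction}

Our general references are~\cite{jech} and~\cite{Kan}, and our conventions are collected in Section~\ref{sub.notation}. We study the following notion, due to Viale~\cite{Via}.

\begin{definition}
Let $\theta$ be an uncountable strong limit cardinal and $M\prec H_\theta$. Let $\kappa_M$ be the least ordinal which is an element but not a subset of $M$. We consider only models for which it exists.
\begin{enumerate}
\item For $\delta\in\{\aleph_0,\aleph_1\}$, $M$ is \emph{$\delta$-guessing} if, whenever $d\subseteq X\in M$ and $d\cap Z\in M$ for all $Z\in M$ of size less than $\delta$, there is $e\in M$ with $e\cap M=d\cap M$.
\item A \emph{guessing model} is an $\aleph_1$-guessing model with $\kappa_M\geq\aleph_2$.
\end{enumerate}
\end{definition}

Let $\pi\colon M\to\Mb$ be the transitive collapse and $j$ its inverse. Put $\kappa_0=M\cap\kappa_M=\crit(j)$, and $\kappa_{n+1}=j(\kappa_n)$ as long as $\kappa_n\in\Mb$. Thus $\kappa_1=\kappa_M$.

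\begin{definition}
$M$ is \emph{$n$-high} if $\kappa_n$ is defined and $\otp(M\cap\theta)>\kappa_n$.
\end{definition}

Since $|M|=|M\cap\theta|$, every model of size greater than $\kappa_M$ is $1$-high.

The $\aleph_0$-guessing models are the ranges of the nontrivial elementary embeddings $H_\gamma\to H_\theta$. Building on Magidor~\cite{Mag}, Viale~\cite[Section 3]{Via} arranged them in a hierarchy according to order type. The small ones describe supercompactness, and the $n$-high ones correspond to $n$-hugeness. For all of them $\kappa_M$ is inaccessible. For an $\aleph_1$-guessing model, on the other hand, $\kappa_M$ can be $\aleph_2$, and $\PFA$ provides stationarily many such models of size $\aleph_1$~\cite{VW,Wei}.

Viale suggested that the passage from large cardinals to guessing models can be reversed. The first open problem of~\cite{Via} asks whether $\PFA$, through its guessing models, makes $\aleph_2$ supercompact in an inner model. His evidence was the following theorem, obtained with Wei\ss~\cite{VW}.
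\begin{quote}
Let $W$ be an inner model with the $\kappa$-covering and $\kappa$-approximation properties in which $\kappa$ is inaccessible. If the guessing models with $\kappa_M=\kappa$ are stationary in $P_\kappa(H_\theta)$ for all large $\theta$, then $\kappa$ is strongly compact in $W$.
\end{quote}
Here $W$ has to be supplied in advance. Without it, the known lower bounds come from the failure of square principles~\cite{Tra,ST}. Blue, Larson and Sargsyan~\cite{BLS} have shown that even the failure of square at all uncountable cardinals is weaker than a Woodin limit of Woodin cardinals. Large cardinals beyond supercompactness have been recovered at $\aleph_2$ by Fuchino and Usuba (see~\cite[Theorem 32]{Fuc}), who proved that a tightly generically hyperhuge cardinal is hyperhuge in a ground of $V$. Their hypothesis provides both generic elementary embeddings and a bound on the size of the forcings that add them.

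We prove the reversal for the upper part of Viale's hierarchy, assuming only that the guessing models exist.

\begin{theorem}\label{thm.global}
Assume there are guessing models $M$ of arbitrarily large size with $\kappa_M=\kappa$. Then there is an inner model $W$ of $\ZFC$, with the $\omega_1$-covering and $\omega_1$-approximation properties, in which $\kappa$ is supercompact. Moreover $W$ has $\aleph_0$-guessing models $M$ of arbitrarily large size with $\kappa_M=\kappa$.
\end{theorem}

A single model already has great strength.

\begin{theorem}\label{thm.single}
Assume there is a $1$-high guessing model $M$ with $\kappa_M>\aleph_2$. Then there is a transitive model of $\ZFC$ with an almost huge cardinal.
\end{theorem}

A mild assumption, which is automatic if $2^{\aleph_0}=\kappa_M$, gives a result level by level.

\begin{theorem}\label{thm.nhuge}
Let $n\geq1$ and let $M$ be an $n$-high guessing model containing fewer than $\kappa_M$ reals. If $\kappa_M=\aleph_2$, assume $n\geq2$. Then $\kappa_0$ is $n$-huge in a transitive model of $\ZFC$ of height $\kappa_{n+1}$.
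\end{theorem}

Mitchell's forcing supplies the matching upper bounds.

\begin{corollary}\label{cor.equi}
Over $\ZFC$ the following hold.
\begin{enumerate}
\item The existence of arbitrarily large guessing models with $\kappa_M=\aleph_2$ is equiconsistent with the existence, for some $\kappa$, of arbitrarily large $\aleph_0$-guessing models with $\kappa_M=\kappa$. Both are consistent relative to a $2$-huge cardinal.
\item Let $m=2$ and $n\geq2$, or $m=3$ and $n\geq1$. The existence of an $n$-high guessing model with $\kappa_M=2^{\aleph_0}=\aleph_m$ is consistent relative to an $(n+1)$-huge cardinal, and implies the consistency of an $n$-huge cardinal.
\end{enumerate}
\end{corollary}

Our arguments need models whose order type exceeds $\kappa_M$. They do not settle Viale's problem for the models of size $\aleph_1$ given by $\PFA$.

The idea is the following. The collapse of a $1$-high model is a transitive structure with the approximation property which reaches above $\kappa_M$. By elementarity, a structure $W$ of height $\kappa_M$ with this property is an \emph{element} of $M$. If $W$ has few reals, a comparison argument places $W$ inside $\Mb$, so that $j$ can be applied to it. Then $j(W)$ end-extends $W$, and the restriction of $j$ to $W$ belongs to $j(W)$ by approximation. When $M$ has many reals, we reduce their number by intersecting finitely many such structures. The intersection may fail to satisfy the axiom of choice, which is then restored by forcing.

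Section~\ref{sect.basic} collects the properties of collapsed guessing models, and Section~\ref{sect.comparison} contains the comparison arguments. Theorem~\ref{thm.global} is proved in Section~\ref{sect.supercompact}, Theorems~\ref{thm.nhuge} and~\ref{thm.single} in Section~\ref{sect.huge}, and Corollary~\ref{cor.equi} in Section~\ref{sect.consistency}.

\subsection{Notation}\label{sub.notation}

Reals are subsets of $\omega$. Cardinalities are computed in $V$ unless we say otherwise. $\ZFC^-$ is $\ZFC$ without power set, formulated with collection and the well-ordering principle. For a transitive $N\models\ZFC^-$ and an ordinal $\gamma$, $H_\gamma^N$ is the set of $x\in N$ such that $N$ contains a bijection between $\trcl(\{x\})$ and an ordinal below $\gamma$. If $\gamma$ is a cardinal of $V$, this set is $N\cap H_\gamma$. We write $\pi_X$ for the collapsing map of $X\prec H_\theta$.

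When a guessing model $M$ is fixed, $\pi$, $j$, $\Mb$ and $\kappa_n$ are as above, and $\kappa=\kappa_M$. The cardinal $\kappa$ is regular~\cite[Proposition 2.1]{Via}, and hence so is each $\kappa_n$ with $n\geq1$. An element of $M$ is a subset of $M$ if and only if it has size less than $\kappa$. Every set in $\Mb$ is in bijection there with an ordinal. So if $\nu\in\Mb$ is a cardinal of $V$, then $\Mb$ is correct about which sets have size less than $\nu$.

\section{Basic properties of collapsed guessing models}\label{sect.basic}

\begin{definition}
Let $N$ be a transitive set. A set $d$ is \emph{$N$-approximated} if $d\cap z\in N$ for every countable $z\in N$. We say that $N$ has the \emph{approximation property} if $\omega_1^N=\omega_1$ and every $N$-approximated subset of an element of $N$ belongs to $N$.

For a regular cardinal $\nu\geq\aleph_2$, a \emph{$\nu$-model} is a transitive $N\models\ZFC^-$ with the approximation property such that $\nu\subseteq N\subseteq H_\nu$ and every subset of $N$ of size less than $\nu$ is contained in an element of $N$.
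\end{definition}

For example, $H_\nu$ is a $\nu$-model. If $N$ is a $\nu$-model, a subset of $N$ of size less than $\nu$ belongs to $N$ as soon as it is $N$-approximated or definable over $N$.

\begin{proposition}\label{prop.basic}
Let $M$ be a guessing model.
\begin{enumerate}
\item\label{b.approx} $\Mb$ has the approximation property.
\item\label{b.cover} Let $N$ be $\Mb$ or a $\nu$-model. If $a\subseteq u\in N$, there is $b\in N$ with $a\subseteq b$ and $|b|\leq|a|+\aleph_0$.
\item\label{b.kunen} $j(\mu)>\mu$ for every ordinal $\mu\geq\kappa_0$ in $\Mb$.
\item\label{b.transfer} Let $\nu\geq\aleph_2$ be regular and $\nu,N\in\Mb$. Then $N$ is a $\nu$-model if and only if $j(N)$ is a $j(\nu)$-model. In particular $\pi(H_{j(\nu)})$ is a $\nu$-model.
\item\label{b.restrict} If $N$ is a $\nu$-model and $\nu'\in[\aleph_2,\nu]$ is regular, then $N\cap H_{\nu'}$ is a $\nu'$-model.
\end{enumerate}
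\end{proposition}

\begin{proof}
\ref{b.approx} Let $d\subseteq u\in\Mb$ be $\Mb$-approximated. A countable $Z\in M$ has the form $j(z)=j[z]$, and $j[d]\cap Z=j(d\cap z)\in M$. So $j[d]=e\cap M$ for some $e\in M$, and $d=\pi(e)$.

\medskip

\ref{b.cover} We may assume that $u$ is an ordinal, and we argue by induction on $\zeta=|a|$.

Suppose $a$ is countably infinite, and let $y\subseteq u^{<\omega}$ be the set of finite initial segments of an enumeration of $a$. If $y\cap z$ is infinite for some countable $z\in N$, the ranges of the members of $z\cap u^{<\omega}$ cover $a$. Otherwise $y$ is $N$-approximated, so $y\in N$ and $a\in N$.

Suppose $\zeta$ is uncountable. By induction there is an increasing sequence $\langle b_i:i<\cf\zeta\rangle$ of subsets of $u$, each in $N$ and of size less than $\zeta$, whose union contains $a$. If $\cf\zeta>\omega$, this union is $N$-approximated and we are done. If $\cf\zeta=\omega$, the set $\{b_i:i<\omega\}$ is contained in an element of $N$ (for $\Mb$, use the power set of $u$). Hence it is contained in a countable $c\in N$. Take $b=\bigcup\{x\in c: x\subseteq u,\ \otp x<\zeta\}$.

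\medskip

\ref{b.kunen} Suppose $j(\mu)=\mu\geq\kappa_0$. Then all $\kappa_n$ are defined, and $\rho=\sup_n\kappa_n\leq\mu$ is a singular cardinal. By~\ref{b.cover}, an ordinal of $\Mb$ of countable cofinality has countable cofinality in $\Mb$, so $j$ is continuous at it. In particular $j(\rho)=\rho$.

Let $\tau=(\rho^+)^{\Mb}$. If $\tau<\rho^+$, then $\cf\tau<\rho$, and~\ref{b.cover} gives a cofinal subset of $\tau$ in $\Mb$ of order type less than $\rho$. This is impossible. So $\tau=\rho^+=j(\tau)$, and $M\cap\rho^+$ is unbounded in $\rho^+$ and closed under countable suprema.

Take in $M$ a partition $\langle S_i:i<\kappa\rangle$ of $\{\xi<\rho^+:\cf\xi=\omega\}$ into stationary sets. Each $S_i$ meets $M$, so each $i$ is in $M$. This contradicts $\kappa\not\subseteq M$.

\medskip

\ref{b.transfer} If $N$ is a $\nu$-model, then $\Mb$ believes that it is, so $j(N)$ is a $j(\nu)$-model.

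Conversely, suppose $j(N)$ is a $j(\nu)$-model. Then $\Mb$ believes that $N$ is a $\nu$-model and that~\ref{b.cover} holds for $N$. Let $d\subseteq u\in N$ be $N$-approximated. For a countable $z\in\Mb$, choose a countable $z'\in N$ containing $z\cap u$. Then $d\cap z=(d\cap z')\cap z\in\Mb$. Thus $d\in\Mb$ by~\ref{b.approx}, and so $d\in N$. Finally, by~\ref{b.cover}, a subset of $N$ of size less than $\nu$ is contained in another such subset lying in $\Mb$, and hence in an element of $N$.

\medskip

\ref{b.restrict} The set $N\cap H_{\nu'}=H_{\nu'}^N$ satisfies $\ZFC^-$ and inherits the approximation property. The remaining requirement follows from~\ref{b.cover}.
\end{proof}

\begin{remark}
Part~\ref{b.approx} is well known (see~\cite{Moh}). The countable case of~\ref{b.cover} is due to Krueger~\cite{Kru}, and~\ref{b.kunen} follows Woodin's proof of Kunen's theorem. The argument used for $\tau$ also shows that $\kappa_M$ is never the successor of a singular cardinal. For $\aleph_1$-guessing models, this answers the first half of the third problem in~\cite{Via}.
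\end{remark}

\section{Comparison of models with the approximation property}\label{sect.comparison}

Call $X\prec H_\theta$ \emph{internally unbounded} if, for each $u\in X$, every countable subset of $X\cap u$ is contained in a countable element of $X$. Guessing models are internally unbounded by Proposition~\ref{prop.basic}\ref{b.cover}. So are the unions of $\in$-chains of length $\omega_1$ of countable elementary submodels of $H_\theta$, which we call \emph{test models}. Any set of size at most $\aleph_1$ is contained in a test model, for $\theta$ large enough. The collapsing map of a test model takes its values in $H_{\aleph_2}$.

The next lemma uses an argument of Hamkins~\cite{Ham}.

\begin{lemma}\label{lem.trace}
Let $X$ be internally unbounded and let $N\in X$ be a $\nu$-model. Then $X\cap N$ is $N$-approximated. Hence $X\cap u\in N$ for all $u\in N$. If $u\in X\cap N$, then $\pi_X(u)$ and $\pi_X\rest(X\cap u)$ belong to $N$.
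\end{lemma}

\begin{proof}
Let $z\in N$ be countable. Cover $z\cap X$ by a countable $c\in X$ with $c\subseteq N$. By Proposition~\ref{prop.basic}\ref{b.cover} and elementarity, $c$ is contained in a countable $c'\in X\cap N$. Since $c'\subseteq X$, we have $z\cap X=z\cap c'\in N$.

For the last assertion let $t=\trcl(\{u\})$. Then $\pi_X\rest(X\cap t)$ is the collapsing map of the set $X\cap t\in N$, so it belongs to $N$.
\end{proof}

\begin{lemma}\label{lem.test}
Let $X$ be internally unbounded, let $N\in X$ be a $\nu$-model and let $x\in X\cap H_\nu$. Then
\[
x\in N\iff\pi_X(x)\in N.
\]
\end{lemma}

\begin{proof}
One direction is Lemma~\ref{lem.trace}. Suppose $x\notin N$. By foundation and elementarity there is $y\in X\cap\trcl(\{x\})$ with $y\subseteq N$ and $y\notin N$. Since $|y|<\nu$, the set $y$ is not $N$-approximated. So there is a countable $z\in X\cap N$ with $y\cap z\notin N$. Now $z\subseteq X$, the map $\pi_X\rest z$ is in $N$, and
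\[
y\cap z=\{a\in z:\pi_X(a)\in\pi_X(y)\}.
\]
Therefore $\pi_X(y)\notin N$. As $\pi_X(y)\in\trcl(\{\pi_X(x)\})$, also $\pi_X(x)\notin N$.
\end{proof}

\begin{proposition}\label{prop.compare}
Let $N,N_0,\dots,N_k$ be $\nu$-models, let $W=N_0\cap\dots\cap N_k$ and let $r=W\cap H_{\aleph_2}$.
\begin{enumerate}
\item\label{c.sub} If $r\subseteq N$, then $W\subseteq N$.
\item\label{c.approx} If $r$ is $N$-approximated, then so is $W$.
\end{enumerate}
\end{proposition}

\begin{proof}
\ref{c.sub} Given $x\in W$, take a test model $X$ containing $x$ and all the models. By Lemma~\ref{lem.test}, $\pi_X(x)\in r\subseteq N$, and by the same lemma $x\in N$.

\ref{c.approx} Given a countable $z\in N$, take a test model $X$ containing $z$ and all the models. Then
\[
z\cap W=\{x\in z:\pi_X(x)\in r\cap\pi_X(z)\}.
\]
Both $\pi_X\rest z$ and $r\cap\pi_X(z)$ belong to $N$.
\end{proof}

In particular a $\nu$-model is determined by its intersection with $H_{\aleph_2}$. This special case is a form of the uniqueness theorem of Hamkins and Laver~\cite{Lav}, and is close to Viale's theorem on isomorphism types~\cite[Section 5]{Via}. The case of intersections will be needed for Theorem~\ref{thm.single}.

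The last lemma of this section says that a guessing model collapses any of its $\lambda$-models with few reals to an initial segment of that same model.

\begin{lemma}\label{lem.condense}
Let $M$ be a guessing model and let $N\in M$ be a $\lambda$-model with fewer than $\kappa_M$ reals. Then $\pi(N)=H^N_{\pi(\lambda)}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem.trace}, $\pi(N)\subseteq N$. Since $\pi(N)$ is a model of $\ZFC^-$ of height $\pi(\lambda)$, it is contained in $H^N_{\pi(\lambda)}$.

For the other inclusion it suffices to show that $\pi(N)$ contains every $a\in N$ with $a\subseteq\tau\times\tau$ and $\tau<\pi(\lambda)$. The set of reals of $N$ belongs to $M$ and has size less than $\kappa$. So it is a subset of $M$, and hence of $\pi(N)$.

Let $f\in\pi(N)$ be a function with domain $\omega$. Then $\{m:f(m)\in a\}$ is a real of $N$, and so it lies in $\pi(N)$. Thus $a$ is $\pi(N)$-approximated. By elementarity, each countable subset of $\tau\times\tau$ in $\Mb$ is covered by a countable element of $\pi(N)$. Hence $a$ is $\Mb$-approximated, and $a\in\Mb$. Since $\Mb$ believes that $\pi(N)$ has the approximation property, $a\in\pi(N)$.
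\end{proof}

\section{Supercompactness in an inner model}\label{sect.supercompact}

Call $r\subseteq H_{\aleph_2}$ \emph{tall} if for every regular $\nu\geq\aleph_2$ there is a $\nu$-model $N$ with $N\cap H_{\aleph_2}=r$. By Proposition~\ref{prop.compare} this model is unique, and we call it $N_r^\nu$. Let $W_r=\bigcup_\nu N_r^\nu$.

\begin{lemma}\label{lem.class}
If $r$ is tall, then $W_r$ is an inner model of $\ZFC$ with the $\omega_1$-covering and $\omega_1$-approximation properties, and $W_r\cap H_\nu=N_r^\nu$ for every regular $\nu\geq\aleph_2$.
\end{lemma}

\begin{proof}
The equality follows from uniqueness and Proposition~\ref{prop.basic}\ref{b.restrict}. If $\nu'>|H_\nu|$ is regular, then $N_r^\nu$ is a definable subset of $N_r^{\nu'}$ of size less than $\nu'$, so it belongs to $W_r$. Thus $W_r$ is transitive, almost universal and closed under the G\"odel operations, and each of its elements can be well-ordered in it. The covering and approximation properties are inherited from the models $N_r^\nu$.
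\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.global}]
By replacement and Proposition~\ref{prop.basic}\ref{b.restrict}, there is a regular $\nu_0\geq\aleph_2$ such that $N\cap H_{\aleph_2}$ is tall for every $\nu_0$-model $N$. Then $H_\theta$ computes tallness correctly for every strong limit $\theta>\nu_0$. The set $H_{\aleph_2}$ is tall, so we can let $\mu$ be the least number of reals in a tall set.

We first show that $\mu<\kappa$. Let $M$ be a guessing model with $\kappa_M=\kappa$ and $\nu_0\in\Mb$. By elementarity, $M$ contains $\mu$ and a tall set $r$ with exactly $\mu$ reals. It also contains $N=N_r^{j(\nu_0)}$. By Proposition~\ref{prop.basic}\ref{b.transfer}, $\pi(N)$ is a $\nu_0$-model, so $\pi(N)\cap H_{\aleph_2}$ is tall. Its reals are those of $M\cap N$, and there are $|M\cap\mu|$ of them. By minimality $|M\cap\mu|=\mu$, that is, $j(\mu)=\mu$. Proposition~\ref{prop.basic}\ref{b.kunen} now gives $\mu<\kappa$.

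There is only a set of possibilities for $r$. So we can fix one tall $r$ with $\mu$ reals which belongs to arbitrarily large guessing models with $\kappa_M=\kappa$. Let $W=W_r$.

Let $\gamma>\kappa$ be a strong limit cardinal. Choose such a model $M$ with $\gamma\in\Mb$, and put $\eta=j(\gamma)$, which is again a strong limit cardinal. Let $\lambda\in M$ be regular with $\lambda>|H_\eta|$, and let $N=N_r^\lambda\in M$. Then $H_\eta^W\in M\cap N$. By Lemma~\ref{lem.trace}, $M\cap H_\eta^W$ belongs to $W$. By Lemma~\ref{lem.condense}, its collapse is $H_\gamma^{\pi(N)}=H_\gamma^W$. Therefore
\[
e=j\rest H_\gamma^W\colon H_\gamma^W\to H_\eta^W
\]
is an elementary embedding which belongs to $W$ and sends its critical point $\kappa_0$ to $\kappa$. In $W$, its range is an $\aleph_0$-guessing model of size at least $\gamma$.

It remains to see that $\kappa$ is supercompact in $W$. Work in $W$, and suppose $\xi\geq\kappa$ is least such that $\kappa$ is not $\xi$-supercompact. Take $e$ as above with $\gamma>\xi$. Since $\xi$ is definable from $\kappa$ in $H_\eta$, we have $\xi=e(\bar\xi)$ for some $\bar\xi\geq\kappa_0$, and $\kappa_0$ is not $\bar\xi$-supercompact. By Proposition~\ref{prop.basic}\ref{b.kunen}, $\bar\xi<\xi$.

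For $\kappa_0\leq\zeta<\kappa$, the measure $\{A\subseteq P_{\kappa_0}\zeta:e[\zeta]\in e(A)\}$ shows that $\kappa_0$ is $\zeta$-supercompact. Hence $\kappa\leq\bar\xi<\xi$, and $\kappa$ is $\bar\xi$-supercompact. But a cardinal which is supercompact up to a $\bar\xi$-supercompact cardinal is itself $\bar\xi$-supercompact~\cite[Section 22]{Kan}. This is a contradiction.
\end{proof}

\section{Hugeness from a single guessing model}\label{sect.huge}

\subsection{Models with few reals}

We use the following characterization~\cite[Section 24]{Kan}. Given $\kappa_0<\dots<\kappa_n$, the cardinal $\kappa_0$ is $n$-huge if there is a $\kappa_0$-complete normal fine ultrafilter on
\begin{equation}\label{eq.Z}
\{x\subseteq\kappa_n:\otp(x\cap\kappa_{i+1})=\kappa_i\text{ for all }i<n\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm.nhuge}]
Let $\nu=\kappa_n$ and $\lambda=\kappa_{n+1}$. The hypotheses ensure that $\kappa_{n-1}\geq\omega_2$. By Proposition~\ref{prop.basic}\ref{b.transfer}, $N=\pi(H_\lambda)$ is a $\nu$-model, and it has fewer than $\kappa$ reals. Since $\kappa,\nu\in M$, elementarity gives a $\nu$-model $W\in M$ with fewer than $\kappa$ reals.

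By Lemma~\ref{lem.condense},
\[
W\cap H_{\aleph_2}\subseteq H^W_{\kappa_{n-1}}=\pi(W)\subseteq N.
\]
So $W\subseteq N$ by Proposition~\ref{prop.compare}. Every countable subset of $W$ is contained in an element of $W$. The approximation property of $\Mb$ therefore gives:
\begin{equation}\label{eq.amenable}
\text{if $A\subseteq W$ and $A\cap u\in W$ for all $u\in W$, then $A\in\Mb$.}
\end{equation}
In particular $W\in\Mb$, and $W^*=j(W)$ is a $\lambda$-model. The set of reals of $W$ is an element and a subset of $M$, so $j$ fixes it. Thus $W^*$ has the same reals as $W$, and Lemma~\ref{lem.condense} yields
\[
W=\pi(W^*)=H_\nu^{W^*}.
\]
By~\eqref{eq.amenable}, every subset of $W$ which lies in $W^*$ belongs to $\Mb$.

Next we check that $W^*\models\ZFC$. Let $\tau<\kappa_0$. The set $P(\tau)\cap W^*$ belongs to $M$. Its elements lie in $\Mb$ and are fixed by $j$, so it is also a subset of $M$. Hence it has size less than $\kappa$ and belongs to $W^*$. By elementarity of $M$, the same holds for all $\tau<\kappa$. So $\kappa_1$ is inaccessible in $W^*$.

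If $1\leq i<n$ and $\kappa_i$ is inaccessible in $W^*$, then it is inaccessible in $W$, and so $\kappa_{i+1}$ is inaccessible in $W^*$. Thus $\nu$ is inaccessible in $W^*$. It follows that $W\models\ZFC$, and hence $W^*\models\ZFC$.

Let $Z$ be the set~\eqref{eq.Z} as computed in $W^*$. Its members are bounded in $\nu$, so $Z\subseteq W$. The set $s=j[\nu]=M\cap\lambda$ is bounded in $\lambda$, so $s\in W^*$ by Lemma~\ref{lem.trace}. Hence $s\in j(Z)$. Put
\[
U=\{A\in P(Z)\cap W^*:s\in j(A)\}.
\]
The sequences of subsets of $Z$ of length at most $\nu$ in $W^*$, and the choice functions on $Z$ in $W^*$, are coded by subsets of $W$. So $j$ can be applied to them, and the usual verification shows that $U$ is a $\kappa_0$-complete normal fine ultrafilter over $W^*$.

It remains to show that $U\in W^*$. Let $\langle A_m:m<\omega\rangle\in W^*$ be a sequence of subsets of $Z$, and let $A=\{(m,x):x\in A_m\}\in\Mb$. For every $x\in Z$ the real $\{m:(m,x)\in A\}$ is in $W$. Applying $j$, we get
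\[
\{m:A_m\in U\}=\{m:(m,s)\in j(A)\}\in W^*.
\]
So $U$ is $W^*$-approximated. It belongs to $W^*$ and witnesses there that $\kappa_0$ is $n$-huge.
\end{proof}

\subsection{Models with any number of reals}

We now drop the assumption on the reals. The model we obtain at first satisfies only $\ZF$.

\begin{proposition}\label{prop.zf}
Let $M$ be a $1$-high guessing model with $\kappa>\aleph_2$. There is a transitive model $W\in M\cap\Mb$ of $\ZF$ of height $\kappa$ such that, letting $W^*=j(W)$,
\[
W\cap V_{\kappa_0}\prec W=W^*\cap V_\kappa\prec W^*\qquad\text{and}\qquad j\rest W\in W^*.
\]
\end{proposition}

\begin{proof}
Let $\lambda=\kappa_2$ and $N=\pi(H_\lambda)$, which is a $\kappa$-model. Since $\kappa_0>\omega_2$, we have $N\cap H_{\aleph_2}=M\cap H_{\aleph_2}$, and $\pi$ is the identity on this set.

Call a finite sequence $N_0,\dots,N_k$ of $\kappa$-models a \emph{system} if its \emph{root}
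\[
r=N_0\cap\dots\cap N_k\cap H_{\aleph_2}
\]
is $N_i$-approximated for every $i$. The model $H_\kappa$ alone forms a system. Choose in $M$ a system whose root $r$ has the least possible size $\mu$, and let $W=N_0\cap\dots\cap N_k$.

\begin{claim}
$W\subseteq N$.
\end{claim}

\begin{proof}
We check that $N_0,\dots,N_k,N$ is a system. Its root is $r\cap N=r\cap M=\pi(r)$. This set belongs to $\Mb$, so it is $N$-approximated. It is $N_i$-approximated because $r$ is and, by Lemma~\ref{lem.trace}, so is $M\cap N_i$.

By minimality, $|M\cap\mu|=|M\cap r|=\mu$. So $j(\mu)=\mu$, and $\mu<\kappa_0$ by Proposition~\ref{prop.basic}\ref{b.kunen}. Therefore $r\subseteq M\cap H_{\aleph_2}\subseteq N$, and Proposition~\ref{prop.compare}\ref{c.sub} applies.
\end{proof}

Write $W_\xi=W\cap V_\xi$.

\begin{claim}
For all $\xi<\kappa$ we have $|W_\xi|<\kappa$ and $W_\xi\in W$. Moreover $W\models\ZF$.
\end{claim}

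\begin{proof}
Suppose $\xi<\kappa$ is least with $|W_\xi|\geq\kappa$. Then $\xi\in M$, and $\xi=\zeta+1$ for some $\zeta$ since $\kappa$ is regular. The transitive set $W_\zeta$ is an element and a subset of $M$, so $j$ fixes all of its subsets in $\Mb$. As $W\subseteq\Mb$, we get $W_\xi\subseteq M$. But $W_\xi\in M$, so $|W_\xi|<\kappa$, a contradiction.

By Proposition~\ref{prop.compare}\ref{c.approx}, $W$ is $N_i$-approximated for each $i$, and hence so is $W_\xi$. Since $|W_\xi|<\kappa$, the set $W_\xi$ belongs to every $N_i$, that is, to $W$.

It follows that every set definable over $W_\xi$ is in $W$. Since $W_\xi\prec W$ for club many $\xi<\kappa$, separation holds in $W$. The sets $W_\xi$ then give pairing, union and power set, and they give collection by the regularity of $\kappa$.
\end{proof}

Every countable subset of $W$ lies in some $W_\xi$, so $W$ is $\Mb$-approximated. Thus $W\in\Mb$, and $W^*=j(W)$ is a transitive model of $\ZF$ of height $\lambda$. By the last claim $M\cap W=W_{\kappa_0}$. Hence $W_{\kappa_0}\prec W$ and $j(W_{\kappa_0})=W$. Applying $j$ gives $W=W^*\cap V_\kappa\prec W^*$.

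The model $W$ has the following two properties.
\begin{enumerate}[label={\upshape(\alph*)}]
\item If $a\subseteq u\in W$ and $|a|\leq\aleph_1$, then $a$ is contained in an element of $W$ of size at most $\aleph_1$.
\item If $d\subseteq u\in W$ and $d\cap z\in W$ for all $z\in W$ of size at most $\aleph_1$, then $d\in W$.
\end{enumerate}
For (a), take a test model $X\supseteq a\cup\{N_0,\dots,N_k\}$. Then $X\cap u\in W$ by Lemma~\ref{lem.trace}. For (b), note that by (a) such a set $d$ is $N_i$-approximated for each $i$. Both properties hold of $W$ in $\Mb$ as well. By elementarity of $j$, they hold of $W^*$ in $V$.

The set $j[W]$ has size $\kappa<\lambda$, so it is contained in an element of $W^*$. Let $z\in W^*$ have size at most $\aleph_1$. By (a), $j^{-1}[z]$ is contained in some $y\in W$ of size at most $\aleph_1$. Since $j(y)=j[y]$,
\[
z\cap j[W]=z\cap j(y)\in W^*.
\]
By (b) for $W^*$, $j[W]\in W^*$. Finally, $j\rest W$ is the inverse of the collapsing map of $j[W]$, so it is in $W^*$ too.
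\end{proof}

\subsection{Restoring the axiom of choice}

Until the end of the proof of Proposition~\ref{prop.choice} we work in $\ZF$. The forcing and its analysis are due to Woodin~\cite{Woo}. We give the details because we have to lift a particular embedding.

An ordinal $\delta>\omega$ is \emph{inaccessible} if no set in $V_\delta$ maps cofinally into $\delta$. We take Magidor's characterization as the definition of supercompactness. Thus $\delta$ is \emph{supercompact} if for every limit $\xi>\delta$ and every $a\in V_\xi$ there are $\bar\xi<\delta$ and an elementary $h\colon V_{\bar\xi}\to V_\xi$ with $a$ in its range and $h(\crit h)=\delta$.

Such a map $h$ is the identity on $V_{\crit h}$. So if a function from a set in $V_\delta$ to $\delta$ is in the range of $h$, its values lie below $\crit h$. Hence supercompact cardinals are inaccessible. They remain supercompact after forcing with a poset in $V_\delta$, since $h$ lifts whenever the poset is in its range. When lifting, we always take $V_\xi$ to satisfy a large finite fragment of $\ZF$.

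For a cardinal $\rho$, the principle $\DC_\rho$ concerns nonempty trees of sequences of length less than $\rho$ which have no maximal nodes and contain the union of each chain whose union has length less than $\rho$. It says that every such tree has a branch of length $\rho$. $\DC_{<\rho}$ means $\DC_\zeta$ for all $\zeta<\rho$. A poset is \emph{$\rho$-closed} if decreasing sequences of length less than $\rho$ have lower bounds. We use the following standard facts (see~\cite[Chapter 8]{JechAC} and~\cite{GJ}).

\begin{fact}\label{fact.dc}
If $\rho$ is regular and $\DC_{<\rho}$ holds, then $\rho$-closed forcing preserves $\DC_{<\rho}$ and adds no sequences of ground model sets of length less than $\rho$. If $\delta$ is a singular limit cardinal, then $\DC_{<\delta}$ implies $\DC_\delta$. Finally, $\DC_\delta$ implies that $\delta^+$ is regular.
\end{fact}

For regular $\rho<\delta$, let $\Col(\rho,{<}\delta)$ consist of the functions $q$ whose domain is a subset of $\delta\times\rho$ of size less than $\rho$ and which satisfy $q(\xi,\zeta)\in V_{1+\xi}$. It is ordered by reverse inclusion. The domains are canonically well-ordered. Hence the union of a directed family of conditions indexed by an ordinal below $\rho$ is a condition.

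\begin{lemma}[Woodin]\label{lem.dc}
Assume that $\rho$ is regular, $\DC_{<\rho}$ holds and $\delta>\rho$ is supercompact. Then $\Col(\rho,{<}\delta)$ forces $\DC_\rho$ and $\delta=\rho^+$.
\end{lemma}

\begin{proof}
Let $H$ be generic and let $\dot T$ be a name. Take $h\colon V_{\bar\xi}\to V_\xi$ with $\rho$ and $\dot T$ in its range, and let $\bar\delta=\crit h>\rho$. Then $\bar H=H\cap V_{\bar\delta}$ is generic for $\Col(\rho,{<}\bar\delta)$, and $h$ lifts to $V_{\bar\xi}[\bar H]\to V_\xi[H]$.

If $\dot T$ names a function from $\rho$ to $\delta$, its values therefore lie below $\bar\delta$. So $\delta=\rho^+$ in $V[H]$.

Suppose $\dot T$ names a tree $T$ as in $\DC_\rho$, and let $\bar T=h^{-1}(T)$. The nodes of $\bar T$ have names in a fixed element of $V_{\bar\xi}$, which is well-orderable in $V[H]$. Given a sequence of fewer than $\rho$ nodes of $\bar T$, we can thus choose a sequence of names for them. By Fact~\ref{fact.dc} the sequence of names lies in $V$, and so in $V_{\bar\xi}$. Hence the sequence of nodes lies in $V_{\bar\xi}[\bar H]$. It follows that in $V[H]$ the tree $\bar T$ is well-orderable and satisfies the hypothesis of $\DC_\rho$. So it has a branch of length $\rho$, whose pointwise image under $h$ is a branch of $T$.
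\end{proof}

\begin{proposition}\label{prop.choice}
Assume that $\alpha<\kappa<\beta$ are supercompact and that $V_\kappa$ and $V_\beta$ compute supercompactness correctly. Let $e\colon V_\kappa\to V_\beta$ be elementary with critical point $\alpha$ and $e(\alpha)=\kappa$. Then there is a generic extension $V[G]$ such that $V[G]_\beta$ satisfies $\ZFC$ and ``$\alpha$ is almost huge''.
\end{proposition}

\begin{proof}
We have $V_\alpha\prec V_\kappa\prec V_\beta$, so $\alpha$, $\kappa$ and $\beta$ are limits of supercompact cardinals. Let $\langle\delta_i:i\leq\beta\rangle$ enumerate $\omega$, the supercompact cardinals up to $\beta$, and their limits. Then $\delta_i=i$ for $i\in\{\alpha,\kappa,\beta\}$.

Define an iteration $\langle\PP_i:i\leq\beta\rangle$, with generic filters $G_i$, as follows. In $V[G_i]$, let $\rho_i$ be the least regular cardinal $\geq\delta_i$, and force with $\Col(\rho_i,{<}\delta_{i+1})$. Take direct limits at inaccessible $k$ with $\delta_k=k$, and inverse limits at all other limit stages. At stage $i$ we allow all names which are subsets of $V_{\delta_{i+1}}$. Every name for a condition is canonically equivalent to one of these, so no choice is involved, and $\PP_i\in V_{\delta_{i+1}}$. We regard conditions as functions on their supports. Write $G=G_\beta$.

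The tails of the iteration after stage $i$ are $\rho_i$-closed in $V[G_i]$. Indeed, given a $\PP_i$-name for a decreasing sequence of length $\zeta<\rho_i$, take at each coordinate the canonical name for the union. The possible supports of the terms are indexed by $\PP_i\times\zeta$, so their union is bounded below each later stage where a direct limit is taken.

\begin{claim}
$V[G_i]\models\DC_{<\rho_i}$ and $\rho_i\leq\delta_i^+$. Also $\rho_\kappa=\kappa$ and $\rho_\beta=\beta$.
\end{claim}

\begin{proof}
The first assertion is proved by induction and is trivial for $i=0$. In $V[G_i]$ the cardinal $\delta_{i+1}$ is still supercompact, and so it exceeds $\delta_i^+$. Lemma~\ref{lem.dc} then gives the successor step. At a limit $i$, the closure of the tails and Fact~\ref{fact.dc} show that $\delta_i$ is a limit cardinal and that $\DC_{<\delta_i}$ holds. If $\delta_i$ is singular in $V[G_i]$, the same fact gives $\DC_{\delta_i}$ and $\rho_i=\delta_i^+$.

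Let $\delta\in\{\kappa,\beta\}$, and let $\dot f$ be a $\PP_\delta$-name for a function from some $\zeta<\delta$ to $\delta$. Take $h\colon V_{\bar\xi}\to V_\xi$ with $\dot f$, $\zeta$ and the iteration in its range and $h(\bar\delta)=\delta$, where $\bar\delta=\crit h$. A direct limit is taken at $\bar\delta$, and $h(\PP_{\bar\delta})=\PP_\delta$. So $h$ lifts to $V_{\bar\xi}[G_{\bar\delta}]\to V_\xi[G_\delta]$, and the function has its values below $\bar\delta$.
\end{proof}

By induction on $\xi<\beta$ we have $V[G]_\xi=V[G_\xi]_\xi$. Indeed, stage $\xi$ makes this set well-orderable of size at most $\rho_\xi$, and the later stages add no subsets to it. The cardinals $\kappa$ and $\beta$ are regular in $V[G]$. Hence $V[G]_\beta\models\ZFC$, and $\kappa$ is inaccessible there.

\begin{claim}
Some condition forces $e[G_\kappa]\subseteq G$.
\end{claim}

\begin{proof}
For $i<\kappa$ we have $e(\PP_i)=\PP_{e(i)}$, and for $p\in\PP_\kappa$ we have $e(p)\rest\kappa=p\rest\alpha$. Let $\eta=\sup e[\kappa]<\beta$ and
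\[
S=\bigcup\{\supp(e(p))\setminus\kappa:p\in\PP_\kappa\}\subseteq\eta.
\]
For $k\in S$ let $q(k)$ be the canonical $\PP_k$-name for the union of the values of the names $e(p)(k)$ with $p\in G_\kappa$.

The set $S$ is an allowed support. The ordinal $\eta$ is singular, so no direct limit is taken there. If $k\in(\kappa,\eta)$ is inaccessible, choose $i<\kappa$ with $k<e(i)$. Then $S\cap k$ is the union of the sets $\supp(e(p))\cap[\kappa,k)$ for $p\in\PP_i$. If a direct limit is taken at $k$, each of these is bounded in $k$, and so is their union because $\PP_i\in V_k$.

We now check by induction on $k\geq\kappa$ that $q\rest k$ is a condition and that $p\cup(q\rest k)\leq e(p)\rest k$ for all $p\in\PP_\kappa$. Only the successor step at $k\in S$ needs comment. By the induction hypothesis, $q\rest k$ forces that the conditions $e(p)(k)$, for $p\in G_\kappa$, form a directed family. If $k<e(i)$, this family is indexed by $G_i$, which in $V[G_\kappa]$ is well-orderable of size less than $\kappa\leq\rho_k$. So its union is a condition.
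\end{proof}

Let $G$ contain such a condition. Put $e^+(\tau^G)=e(\tau)^G$ for $i<\kappa$ and $\PP_i$-names $\tau\in V_\kappa$. For each $i<\kappa$ this map is elementary from $V_\kappa[G_i]$ to $V_\beta[G_{e(i)}]$. So it maps $V[G]_\xi$ elementarily into $V[G]_{e(\xi)}$ for each $\xi<\kappa$. Also $e^+\in V[G]_\beta$.

Work in $V[G]_\beta$. For $\alpha\leq\xi<\kappa$ let
\[
U_\xi=\{A\subseteq P_\alpha\xi:e[\xi]\in e^+(A)\}.
\]
These normal fine measures project onto one another. Let $Q$ be the direct limit of their ultrapowers $Q_\xi$, and let $\iota$ be the induced embedding of the universe into $Q$. Since $\kappa$ is regular, $Q$ is well-founded.

A sequence in $Q^\zeta$ with $\zeta<\kappa$ is the pointwise image of a sequence of elements of some $Q_\xi$ with $\xi\geq\zeta$. The latter sequence belongs to $Q_\xi$, and the map $Q_\xi\to Q$ fixes all ordinals up to $\xi$. So $Q$ is closed under sequences of length less than $\kappa$. Finally, the maps $[f]_{U_\xi}\mapsto e^+(f)(e[\xi])$, for $f\colon P_\alpha\xi\to\alpha$, combine to an order-preserving map of $\iota(\alpha)$ into $\kappa$. Hence $\iota(\alpha)\leq\kappa$, and $\iota$ witnesses that $\alpha$ is almost huge.
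\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.single}]
Take $W$ and $W^*$ from Proposition~\ref{prop.zf}, and let $e=j\rest W\in W^*$. Call $\beta$ \emph{good} for a transitive model $Q$ of $\ZF$ if $\beta$ is supercompact in $Q$ and $Q\cap V_\beta\prec Q$.

Let $\xi\in(\kappa_0,\kappa)$ be a limit ordinal and $a\in W\cap V_\xi$. In $W^*$, the map $e\rest(W\cap V_\xi)$ witnesses the instance of supercompactness of $\kappa$ given by $e(\xi)$ and $e(a)$. Since $e\colon W\to W^*$ is elementary, $\kappa_0$ is supercompact in $W$. So $\kappa_0$ is good for $W$, and both $\kappa_0$ and $\kappa$ are good for $W^*$.

Since $W\in M$ and $\kappa_0=M\cap\kappa$, the ordinals good for $W$ are unbounded in $\kappa$. This statement is absolute to $\Mb$, so the ordinals good for $W^*$ are unbounded in $\kappa_2$. Choose such an ordinal $\beta$ above the rank of $e$. In $W^*$ the hypotheses of Proposition~\ref{prop.choice} hold for $\kappa_0$, $\kappa$, $\beta$ and $e$. Now apply that proposition to the collapse of a countable elementary submodel of $W^*$, over which generic filters exist.
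\end{proof}

\section{Consistency of large guessing models}\label{sect.consistency}

We use Mitchell's forcing~\cite{Mit} in the version which adds Cohen reals and collapses to $\mu$ at successor coordinates. For the approximation property of its quotients see~\cite{Ung} and~\cite{Jak}.

\begin{fact}
Let $\mu$ be regular and uncountable, and let $\kappa>\mu$ be inaccessible. There is a $\kappa$-c.c.\ poset $\mathbb{M}(\mu,\kappa)\subseteq V_\kappa$, uniformly definable over $V_\kappa$ from $\mu$, which preserves cardinals up to $\mu$ and forces $\kappa=\mu^+=2^{\aleph_0}$. For every inaccessible $\alpha\in(\mu,\kappa)$, the poset $\mathbb{M}(\mu,\alpha)$ is a regular suborder of $\mathbb{M}(\mu,\kappa)$, and the quotient has the $\omega_1$-approximation property.
\end{fact}

The usual lifting argument (compare~\cite{Wei}) does not depend on the size of the model.

\begin{lemma}\label{lem.lift}
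Let $M\prec H_\theta$ be $\aleph_0$-guessing, let $\mu\in\{\aleph_1,\aleph_2\}$ and let $G$ be generic for $\mathbb{M}(\mu,\kappa_M)$. In $V[G]$ there is a guessing model with the same ordinals as $M$.
\end{lemma}

\begin{proof}
Here $\Mb=H_\gamma$ for a strong limit cardinal $\gamma$, and $\kappa_0$ and $\kappa$ are inaccessible. Let $G_0=G\cap\mathbb{M}(\mu,\kappa_0)$. Since $j$ fixes each element of $G_0$, it lifts to $j\colon H_\gamma[G_0]\to H_\theta[G]=H_\theta^{V[G]}$. Let $M'$ be the range of the lifted map.

Suppose $d\subseteq j(u)$ and $d\cap Z\in M'$ for all countable $Z\in M'$. Then $\bar d=j^{-1}[d]$ is a subset of $u$, and $\bar d\cap z=j^{-1}(d\cap j(z))\in V[G_0]$ for every countable $z\subseteq u$ in $V[G_0]$. By approximation $\bar d\in V[G_0]$. So $\bar d\in H_\gamma[G_0]$, and $j(\bar d)\cap M'=d\cap M'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.equi}]
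(1) The equiconsistency follows from Theorem~\ref{thm.global} and Lemma~\ref{lem.lift}. Let $\iota\colon V\to Q$ be a $2$-huge embedding with critical sequence $\langle\lambda_i:i<\omega\rangle$. Then $V_{\lambda_2}\prec V^Q_{\lambda_3}$. For each strong limit $\gamma\in(\lambda_1,\lambda_2)$, the map $\iota\rest H_\gamma$ belongs to $V^Q_{\lambda_3}$. So this model, and hence $V_{\lambda_2}$, has an $\aleph_0$-guessing model $M$ of size $\gamma$ with $\kappa_M=\lambda_1$.

(2) If $2^{\aleph_0}=\kappa_M$, then $M$ has fewer than $\kappa_M$ reals, and Theorem~\ref{thm.nhuge} gives the lower bound. Conversely, let $\iota\colon V\to Q$ be $(n+1)$-huge with critical sequence $\langle\lambda_i:i<\omega\rangle$, and let $\gamma$ be the least strong limit cardinal above $\lambda_n$. Then $\iota[H_\gamma]$ is an $n$-high $\aleph_0$-guessing model in $Q$. By elementarity there is such a model in $V$, and Lemma~\ref{lem.lift} applies.
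\end{proof}

\begin{remark}
The hypothesis of Theorem~\ref{thm.single} does not imply that $V$ has a strongly inaccessible cardinal. Start with a $1$-high $\aleph_0$-guessing $M\prec H_\theta$, where $\theta$ is the least strong limit cardinal above $\kappa_2$, and add a sequence $C$ of $\kappa_2$ Cohen reals. Then $j$ lifts to $\Mb[\bar C]$, where $\bar C=\langle C(j(\xi)):\xi<\kappa\rangle$. The model $V[C]$ is a Cohen extension of $V[\bar C]$, so the proof of Lemma~\ref{lem.lift} gives a $1$-high guessing model in $V[C]$. No cardinal up to $\theta$ is strongly inaccessible there, and we can cut the universe at the first one above $\theta$, if there is one. This guessing model contains $\kappa$ many reals, so Theorem~\ref{thm.nhuge} does not apply to it.
\end{remark}

\section{Conclusions and open problems}

For guessing models of large order type, the correspondence proposed in~\cite{Via} holds in both directions. The following questions are left open here.

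\begin{enumerate}
\item Does a $1$-high guessing model with $\kappa_M=\aleph_2$ give a model with an almost huge cardinal? Proposition~\ref{prop.compare} compares models through their intersections with $H_{\aleph_2}$, and in this case these are too large to be subsets of $M$.

\item Can Chang's conjecture $(\aleph_4,\aleph_3)\twoheadrightarrow(\aleph_3,\aleph_2)$ be witnessed by a guessing model with $\kappa_M=\aleph_3$? By Theorem~\ref{thm.single} this would require an almost huge cardinal. In the models of Section~\ref{sect.consistency}, $\kappa_2$ is weakly inaccessible.

\item Is $\PFA$ consistent with a $1$-high guessing model at $\aleph_2$?

\item Can ``almost huge'' be replaced by ``huge'' in Theorem~\ref{thm.single}? Can the model of Proposition~\ref{prop.zf} always be chosen to satisfy the axiom of choice?
\end{enumerate}

\end{document}
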